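\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tor}{\mathbb{T}^3}
\newcommand{\F}{\mathcal{F}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\Id}{\mathbb{I}}
\newcommand{\PT}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rin}{\rho^{\rm in}}
\newcommand{\uin}{u^{\rm in}}
\DeclareMathOperator{\DIV}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}
\newtheorem{Definition}{Definition}
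\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Remark}{Remark}

\begin{document}

\title{On the limit dynamics of small rigid bodies\\ in a viscous compressible fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how rigid bodies of size $\eps$ move in a three dimensional viscous fluid with pressure $\rho^\gamma$, $\gamma>3/2$, as $\eps\to0$. The results apply to all finite energy weak solutions with suitably prepared data, as long as the limit flow is smooth. A single body of arbitrary shape follows the flow if its mass is $o(\eps)$. If its mass is much larger than $\eps$ and $\gamma>2$, it moves along a straight line. For masses $O(\eps^2)$ we also identify the limit orientation, which is governed by an exterior compressible Stokes flow. We then consider of the order of $\eps^{-3}$ freely moving bodies, initially periodic, at an arbitrary fixed volume fraction. We derive the effective equations of this suspension and prove convergence with rate $\eps$. The limit is not a Navier--Stokes fluid: for all shapes and concentrations its shear stress depends on the past of the flow. The main tool is a stability estimate for weak solutions which is uniform in the size and number of the bodies, although the density has gradients of order $1/\eps$.
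\end{abstract}

\section{Introduction}

This work concerns small rigid bodies which are carried by a viscous compressible fluid and act back on it. We ask how the bodies move when their size $\eps$ tends to zero, and which equations the mixture obeys when they fill a fixed fraction of the volume.

For obstacles that do not move, the homogenization of incompressible flows was classified by Allaire \cite{All}. For compressible flows, large holes lead to Darcy's law \cite{Mas} and very small holes leave no trace \cite{LS,OP}. A single moving body is negligible in an incompressible fluid \cite{LT,HI}. Bravin and Ne\v{c}asov\'a \cite{BN} proved the same for a compressible fluid when $\gamma\ge6$ and the body is not too light. Feireisl, Roy and Zarnescu \cite{FRZ} reached $\gamma>3/2$ for a ball, under restrictions on its density. These two papers describe the limit of the fluid. The limit motion of the body is left open, as is pointed out in \cite{BN}.

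In an incompressible fluid more is known about the trajectory. Light bodies follow the flow \cite{DR,BN:light,BFRZ} and very heavy ones keep their initial velocity \cite{BN:heavy}. The orientation is classically described by Jeffery's ordinary differential equation \cite{Jef}, which is obtained from the steady Stokes equations.

For a concentrated incompressible suspension, L\'evy and Sanchez-Palencia \cite{LSP} found a two-scale model by formal expansions. Rigorous results are available for bodies with given positions \cite{DG} and for moving bodies at small concentration \cite{HS,BFRZ}. For moving inclusions in a compressible fluid, an averaged model was derived in one space dimension by Hillairet, Mathis and Seguin \cite{HMS}. Memory effects are familiar in the homogenization of linearized fluid-structure problems on a fixed geometry \cite{SP,CH}. We know of no earlier result on the limit motion of a small body in a three dimensional compressible fluid, or on the homogenization of such a fluid with moving bodies at positive volume fraction. We address both problems here.

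They have a common difficulty. Near a body the viscous stress and the pressure are of the same order, so in a time of order one the density changes by an amount of order one over a distance $\eps$. The density near the bodies is therefore an unknown of the limit problem. In a suspension it does not converge strongly, so the Lions--Feireisl compactness argument that concludes \cite{BN,FRZ} cannot apply. The usual relative energy method \cite{FJN} fails too. It produces the term $\int(\rho-r)(u-U)\cdot\nabla r$, where $(r,U)$ is the comparison flow, and $|\nabla r|\sim1/\eps$ gives a Gronwall factor $e^{C/\eps}$.

Our idea is to use two comparison velocities. The first one enters the kinetic energy. It is rigid on the true bodies, and its time derivative does not contain their accelerations. The second one transports the comparison density and \emph{equals the true velocity} on each body. Its difference from $u$ vanishes on all the bodies, so a Poincar\'e or Sobolev inequality recovers the lost power of $\eps$.

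Some ingredients are borrowed. Two motions of a body are compared by a change of variables in the weak-strong uniqueness theorem of \cite{KNP}. Controlling the geometry by high order consistency and an inverse inequality is an idea of Strang \cite{Str}. Test functions which are constant near a body come from \cite{FRZ}, and our proof that light bodies follow the flow adapts the relative energy arguments of \cite{BN:light,BFRZ}.

\subsection{Formulation of the problem}

Let $\Omega$ be a bounded smooth domain of $\R^3$ or the torus $\Tor=\R^3/\Z^3$. A \emph{body} is the closure of a bounded smooth domain. Finitely many disjoint bodies $\calS_i\subset\Omega$ move by isometries $\eta_i(t)$. We write $\calS_i(t)=\eta_i(t)\calS_i$, $\F(t)=\Omega\setminus\bigcup_i\calS_i(t)$ and $\F_0=\F(0)$. The equations are
\begin{equation}\label{sys}
\begin{aligned}
&\partial_t\rho+\DIV(\rho u)=0,\qquad \partial_t(\rho u)+\DIV(\rho u\otimes u)=\DIV\big(\bbS(\nabla u)-p(\rho)\Id\big)&&\text{in }\F(t),\\
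&u=h_i'+\omega_i\times(x-h_i)\ \text{ on }\partial\calS_i(t),\qquad u=0\ \text{ on }\partial\Omega,\\
&m_ih_i''=\int_{\partial\calS_i(t)}(\bbS-p\Id)n,\qquad(\mathcal J_i\omega_i)'=\int_{\partial\calS_i(t)}(x-h_i)\times(\bbS-p\Id)n .
\end{aligned}
\end{equation}
Here $m_i$, $h_i$, $\omega_i$ and $\mathcal J_i$ are the mass, centre of mass, angular velocity and inertia matrix of the body, and $n$ is its outer normal. The constitutive laws are
\[
\bbS(L)=\mu(L+L^T)+\lambda(\tr L)\Id,\quad\mu>0,\quad3\lambda+2\mu\ge0,\qquad p(\rho)=\rho^\gamma,\quad\gamma>3/2 .
\]
We set $P(\rho)=\rho^\gamma/(\gamma-1)$. On the torus we lift everything to $\R^3$, so that a deformation differs from the identity by a periodic map.

We often use Lagrangian coordinates $a$. If $X(t,a)$ is a flow, $F=\nabla X$ and $\varrho$ is the initial density, the momentum equation reads $\varrho\,\partial_t^2X=\DIV_a\PT(\varrho,F,\partial_tF)$, where
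\[
\PT(\varrho,F,\dot F)=\Big(\bbS(\dot FF^{-1})-p\big(\varrho/\det F\big)\Id\Big)\cof F,\qquad\cof F=(\det F)F^{-T}.
\]
A field $\psi$ is called \emph{$X$-rigid} on a body if $\psi=c+o\times X$ there, with constant vectors $c$ and $o$. It is called \emph{rigid} if this holds with $X$ the identity.

\subsection{Definition of weak solutions}

The initial density $\rin$ is bounded and has a positive lower bound. The initial velocity $\uin\in L^2(\Omega)$ is rigid on each body. On the torus, $H^1_0$ means $H^1$.

\begin{Definition}\label{def}
A triple $(\rho,u,(\eta_i))$ is a weak solution of \eqref{sys} on $(0,T)$ if the following holds.
\begin{itemize}
\item $0\le\rho\in L^\infty(0,T;L^\gamma(\Omega))$ and $u\in L^2(0,T;H^1_0(\Omega))$. The isometries $\eta_i$ are absolutely continuous in time and $\eta_i(0)={\rm id}$.
\item $u(t,\eta_i(t)a)=\partial_t\eta_i(t)a$ and $\rho(t,\eta_i(t)a)=\rin(a)$ for a.e.\ $t$ and a.e.\ $a\in\calS_i$.
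\item Extended by zero or periodically, $\rho$ and $u$ satisfy the continuity equation with datum $\rin$ in the sense of distributions on $[0,T)\times\R^3$.
\item For all $\varphi\in C_c^\infty([0,T)\times\Omega)$ which are rigid in $x$ on a neighbourhood of each set $\bigcup_t\{t\}\times\calS_i(t)$,
\[
\int_\Omega\rin\uin\cdot\varphi(0)+\int_0^T\!\!\int_\Omega\rho u\cdot(\partial_t+u\cdot\nabla)\varphi+p(\rho)\DIV\varphi-\bbS(\nabla u):\nabla\varphi=0 .
\]
\item For a.e.\ $\tau$,
\[
\int_\Omega\tfrac12\rho|u|^2(\tau)+\int_{\F(\tau)}P(\rho(\tau))+\int_0^\tau\!\!\int_\Omega\bbS(\nabla u):\nabla u\le\int_\Omega\tfrac12\rin|\uin|^2+\int_{\F_0}P(\rin).
\]
\end{itemize}
\end{Definition}

This is the notion of Feireisl \cite{Fei}, who proved global existence in bounded domains for $\gamma>3/2$; see also \cite{FRZ}. Collisions and vacuum are allowed. Our proofs use only the properties listed above.

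\section{Main results and discussion}

We consider two microscopic geometries.
\begin{itemize}
\item[(I)] \emph{Isolated body.} There is one body $\calS=\calS^1\subset\R^3$, and $Y=\R^3$.
\item[(P)] \emph{Periodic pattern.} There are bodies $\calS^1,\dots,\calS^M\subset\R^3$ such that all the sets $k+\calS^j$, $k\in\Z^3$, are disjoint, and $Y=\R^3/\Z^3$.
\end{itemize}
In both cases $Y_f$ is the complement of the bodies in $Y$. Let $\calX$ be the Hilbert space of continuous vector fields in $L^6(Y)$ whose gradient belongs to $H^3(Y_f)$ and to each $H^3(\calS^j)$. A \emph{cell deformation} with mean gradient $G$ is a map $Z:\R^3\to\R^3$ with $Z-Gy\in\calX$ and $\inf\det\nabla Z>0$. A \emph{cell test function} for $Z$ is a field $\psi\in H^1(Y)$ which is $Z$-rigid on each body and, in case (I), has compact support.

Choose $\chi^j\in C^\infty_c(\R^3)$ equal to $1$ near $\calS^j$. In case (P) we require that all the integer translates of these functions have disjoint supports. Set
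\[
\theta(y)=y-\sum_{j,k}\chi^j(y-k)\,(y-k),
\]
where $k\in\Z^3$ in case (P) and $k=0$ in case (I). Thus $\theta=k$ near $k+\calS^j$, and $\theta-y\in\calX$.

\medskip
\noindent\textbf{One body.} Let $\Omega$ be a bounded domain containing $0$. Let $(\bar\rho,\bar u)$, with $\bar\rho>0$, be a smooth solution on $[0,T]\times\overline\Omega$ of the compressible Navier--Stokes equations without bodies, with $\bar u=0$ on $\partial\Omega$. Denote its initial data by $(\rho_0,u_0)$ and its flow by $\bar X$. Given $0\le\varrho_*\in L^\infty(\calS)$, we look for cell deformations $Z(t)$ with mean gradient $G(t)=\nabla\bar X(t,0)$ such that
\begin{equation}\label{cellI}
\begin{gathered}
Z(0,y)=y,\qquad Z(t,y)=b(t)+Q(t)y\ \text{ on }\calS,\quad Q(t)\in SO(3),\\
\int_{Y_f}\PT\big(\rho_0(0),\nabla Z,\partial_t\nabla Z\big):\nabla\psi+\int_\calS\varrho_*\,\partial_t^2\bar X(t,0)\cdot\psi=0
\end{gathered}
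\end{equation}
for all cell test functions $\psi$. In Eulerian variables $z=Z(t,y)$, the velocity $v$ and the density $\sigma$ of this flow satisfy
\begin{equation}\label{cStokes}
\partial_t\sigma+\DIV(\sigma v)=0,\qquad\DIV\bbS(\nabla v)=\nabla p(\sigma)
\end{equation}
outside the moving body. At infinity, $\nabla v$ and $\sigma$ approach the values of $\nabla\bar u$ and $\bar\rho$ at the point $\bar X(t,0)$. If $\varrho_*=0$, the body is free of force and torque.

\begin{Theorem}\label{thm:one}
Let $(\rho_\eps,u_\eps,\eta_\eps)$ be weak solutions with the single body $\eps\calS$ and with $\rin_\eps=\rho_0$ in $\F_0$. Let $h_\eps$ be the centre of mass, assume that the mass $m_\eps$ is bounded, and put $\iota_\eps=\int_\Omega\rin_\eps|\uin_\eps-u_0|^2$. The following holds for small $\eps$.
\begin{enumerate}
\item[(i)] If $m_\eps+\iota_\eps=o(\eps)$, then
\[
\|h_\eps-\bar X(\cdot,0)\|^2_{H^1(0,T)}\le C\Big(\eps^2+\frac{m_\eps+\iota_\eps}{\eps}\Big).
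\]
\item[(ii)] Let $\gamma>2$ and $m_\eps/\eps\to\infty$. Let $v_0\in\R^3$ satisfy $tv_0\in\Omega$ for $0\le t\le T$, and assume that $\int_{\F_0}|\uin_\eps-u_0|^2+\int_{\eps\calS}\rin_\eps|\uin_\eps-v_0|^2=O(\eps)$. Then
\[
\|h_\eps'-v_0\|^2_{L^\infty(0,T)}\le C\eps/m_\eps .
\]
\item[(iii)] Problem \eqref{cellI} has a unique solution with $Z-Gy\in C^\infty([0,T_1];\calX)$ for some $T_1\in(0,T]$. Assume that $\eps\rin_\eps(\eps\,\cdot)\to\varrho_*$ in $L^\infty(\calS)$ and that $\iota_\eps=o(\eps^3)$. Then, on every interval $[0,T_1]$ on which this solution exists,
\[
\frac{\eta_\eps(t)(\eps y)-\bar X(t,0)}{\eps}\longrightarrow b(t)+Q(t)y\qquad\text{uniformly for }t\in[0,T_1],\ y\in\calS .
\]
\end{enumerate}
\end{Theorem}

Part (iii) gives the limit orientation $Q$, and the position up to an error much smaller than the body. Bodies of bounded density correspond to $\varrho_*=0$. The system \eqref{cellI} takes the place of Jeffery's equation. Its state includes the density $\sigma$ around the body.

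\medskip
\noindent\textbf{Suspensions.} Now let $\Omega=\Tor$ and $1/\eps\in\mathbb N$, and take the bodies $\eps(k+\calS^j)$ of case (P). Nothing is assumed on their volume fraction. Let $u_0$ be smooth. Let $\rho_0(a,y)$ be positive and smooth on $\Tor\times\overline{Y_f}$ and on each $\Tor\times\calS^j$, and put $m(a)=\int_Y\rho_0\,dy$.

The unknowns of the \emph{effective system} are a macroscopic flow $\bar X(t,a)$ and cell deformations $Z(t,a,\cdot)$ with mean gradient $G=\nabla\bar X(t,a)$. With $\PT=\PT(\rho_0,\nabla_yZ,\partial_t\nabla_yZ)$, the equations are
\begin{equation}\label{eff}
\begin{gathered}
m\,\partial_t^2\bar X=\DIV_a\Sigma,\qquad\Sigma=\int_{Y_f}\PT\,\nabla\theta^T\,dy,\\
\int_{Y_f}\PT:\nabla\psi\,dy=0\quad\text{for all cell test functions }\psi,\\
Z=b^j(t,a)+Q^j(t,a)y\ \text{ on }\calS^j,\quad Q^j\in SO(3),\quad b^1=0,\\
\bar X(0,a)=a,\qquad\partial_t\bar X(0,a)=u_0(a),\qquad Z(0,a,y)=y .
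\end{gathered}
\end{equation}
By the second line, the mean stress $\Sigma$ does not depend on the choice of $\theta$. The condition $b^1=0$ fixes an additive constant. We call a solution \emph{smooth} if $\bar X-a$ and $Z-Gy$ are $C^\infty$ on $[0,T]\times\Tor$ with values in $\R^3$ and $\calX$.

Then $\bar X(t,\cdot)$ is a diffeomorphism, and $\bar\rho=(m/\det G)\circ\bar X^{-1}$ and $\bar u=\partial_t\bar X\circ\bar X^{-1}$ satisfy
\[
\partial_t\bar\rho+\DIV(\bar\rho\bar u)=0,\qquad\partial_t(\bar\rho\bar u)+\DIV(\bar\rho\bar u\otimes\bar u)=\DIV\big(\Sigma_c\circ\bar X^{-1}\big),\qquad\Sigma_c=\frac{\Sigma G^T}{\det G}.
\]
Each material point carries a deforming periodic cell, in which \eqref{cStokes} holds around freely moving bodies. We put $v_1(a,y)=\partial_tZ(0,a,y)-\nabla u_0(a)y$.

\begin{Theorem}\label{thm:susp}
\textup{(a)} The system \eqref{eff} has a unique smooth solution on some interval $[0,T]$, $T>0$.

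\textup{(b)} Let $[0,T]$ be any interval on which a smooth solution exists. There are $\delta,C>0$ with the following property. Assume that $\eps\le\delta$, that $\rin_\eps(x)=\rho_0(x,x/\eps)$ and that
\[
\iota_\eps:=\int_{\Tor}\big|\uin_\eps-u_0-\eps v_1(x,x/\eps)\big|^2\,dx\le\delta\eps^3 .
\]
Then in every weak solution the bodies stay at distance at least $\eps/C$ from each other on $[0,T]$, and
\begin{equation}\label{rate}
\|\sqrt{\rho_\eps}(u_\eps-\bar u)\|_{L^\infty L^2}+\|u_\eps-\bar u\|_{L^2L^2}+\|\rho_\eps-\bar\rho\|_{L^\infty(W^{1,\infty})^*}\le C\eps .
\end{equation}
The motion $\eta_{k,j}$ of every single body satisfies, for $t\le T$ and $a\in\eps(k+\calS^j)$,
\begin{equation}\label{each}
|\eta_{k,j}(t)a-\bar X(t,a)|\le C\eps,\qquad|\nabla\eta_{k,j}(t)-Q^j(t,\eps k)|^2\le C(\eps+\eps^{-3}\iota_\eps).
\end{equation}
Moreover there are uniformly bi-Lipschitz maps $\Psi_\eps(t,\cdot)$ with $|\Psi_\eps-\bar X|\le C\eps$ and
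\begin{equation}\label{twoscale}
\Big\|\rho_\eps\circ\Psi_\eps-\frac{\rho_0}{\det\nabla_yZ}\Big(t,a,\frac a\eps\Big)\Big\|_{L^\infty L^{3/2}}+\Big\|\nabla(u_\eps\circ\Psi_\eps)-\partial_t\nabla_yZ\Big(t,a,\frac a\eps\Big)\Big\|_{L^2L^2}\le C\eps .
\end{equation}
\end{Theorem}

If $u_0=0$ and $\rho_0$ is independent of $y$ in $Y_f$, then $v_1=0$. So the theorem covers a suspension released from rest with any smooth positive fluid density.

The last three lines of \eqref{eff} define the stress $\Sigma_c$ as a functional of the history of $G$. The next statement shows that this dependence on the past is always present.

\begin{Proposition}\label{prop:mem}
Let the initial density in $Y_f$ be a constant, and let $L\ne0$ be symmetric and traceless. Let $\Sigma_c^\delta$ be the stress produced by $G(t)=\Id+\delta g(t)L$, where $g$ is smooth and $g(0)=0$. Then
\[
\frac{d}{d\delta}\Big|_{\delta=0}\Sigma^\delta_c(t):L=\nu\,g'(t)+\int_0^t\mathcal K(t-s)\,g'(s)\,ds ,
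\]
where $\nu>0$ and $\mathcal K$ do not depend on $g$. The kernel $\mathcal K$ is positive and completely monotone, and it decreases strictly to zero.
\end{Proposition}

In particular, the shear stress keeps changing after the deformation has stopped. No choice of viscosity tensor and pressure law in the Navier--Stokes equations reproduces this. The proof also shows that a shear creates microscopic oscillations in a fluid density which is initially constant.

\begin{Remark}
We state what is not proved. We do not treat the critical mass $m_\eps\sim\eps$, nor heavy bodies when $\gamma\le2$. We do not claim that \eqref{cellI} and \eqref{eff} have global solutions. Theorem \ref{thm:susp} is restricted to the torus and to periodic initial positions, and its hypothesis on $\uin_\eps$ excludes an initial layer.
\end{Remark}

\section{Proof of the main theorems}

We first prove the stability estimate. We then solve the cell problems and build approximate flows to which the estimate applies. We write $A\lesssim B$ for $A\le CB$, where $C$ is independent of $\eps$, of the number of bodies and of the weak solution, and $\|\cdot\|_q$ for the $L^q$ norm in space.

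\subsection{The relative energy inequality}

Put $H(\rho|r)=P(\rho)-P(r)-P'(r)(\rho-r)$.

\begin{Lemma}\label{lem:rel}
Consider a weak solution whose bodies stay at positive distance from each other and from $\partial\Omega$ for $t\le\tau_0$. Let $U$ and $r>0$ be Lipschitz on $[0,\tau_0]\times\overline\Omega$, with $U=0$ on $\partial\Omega$ and $U(t,\cdot)$ rigid on each $\calS_i(t)$. Set
\[
e=u-U,\qquad E(t)=\int_\Omega\tfrac12\rho|e|^2+\int_{\F(t)}H(\rho|r),
\]
where $E(0)$ is computed from the data. Then $E(\tau)+\mu\int_0^\tau\|\nabla e\|_2^2\le E(0)+\int_0^\tau\calR$ for a.e.\ $\tau<\tau_0$, with
\begin{align*}
\calR={}&-\int_\Omega\rho e\cdot(\partial_t+u\cdot\nabla)U-\int_{\F(t)}\big(\bbS(\nabla U)-p(r)\Id\big):\nabla e\\
&-(\gamma-1)\int_{\F(t)}H(\rho|r)\DIV U-\int_{\F(t)}(\rho-r)P''(r)\big(\partial_tr+u\cdot\nabla r+r\DIV U\big).
\end{align*}
\end{Lemma}

\begin{proof}
The energy inequality shows that the $\eta_i$ are Lipschitz in time. We first check that $U$ is an admissible test function. Let $U_i$ be the rigid field that equals $U$ on $\calS_i(t)$. Treat $\R^3\setminus\Omega$ as a further body with $U_i=0$. For a cut-off $\beta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, consider
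\[
U+\sum_i\beta\big(\dist(x,\calS_i(t))/s\big)(U_i-U).
\]
These fields are Lipschitz uniformly in $s$, rigid near the bodies, and equal to $U$ outside a set whose measure tends to zero with $s$. Mollification in $(t,x)$ preserves rigidity near the bodies. So we can pass to the limit in the momentum equation by dominated convergence.

The density of each body satisfies the continuity equation. Hence so does $\rho\mathbf 1_{\F(t)}$. From the energy inequality we subtract the momentum equation tested with $U$. We add the continuity equation for $\rho$ tested with $|U|^2/2$, subtract the one for $\rho\mathbf 1_{\F(t)}$ tested with $P'(r)$, and add the identity
\[
\frac d{dt}\int_{\F(t)}p(r)=\int_{\F(t)}(\partial_t+u\cdot\nabla)p(r)+p(r)\DIV u .
\]
The result is $E(\tau)-E(0)\le\int_0^\tau\big(\calR-\int_\Omega\bbS(\nabla e):\nabla e\big)$. Here we used $p'(r)=rP''(r)$ and $p(\rho)-p(r)-p'(r)(\rho-r)=(\gamma-1)H(\rho|r)$. Finally
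\begin{equation}\label{korn}
\int\bbS(\nabla e):\nabla e=\mu\|\nabla e\|_2^2+(\mu+\lambda)\|\DIV e\|_2^2\ge\mu\|\nabla e\|^2_2 .\qedhere
\end{equation}
\end{proof}

If $r$ stays in a compact subset of $(0,\infty)$, then $|\rho-r|\lesssim H^{1/2}+H^{2/3}$, because $\gamma\ge3/2$. Therefore
\begin{equation}\label{dens}
\int_{\F(t)}|\rho-r||\varphi|\lesssim E^{1/2}\|\varphi\|_2+E^{2/3}\|\varphi\|_3 .
\end{equation}

\subsection{A stability estimate uniform in the size and number of the bodies}

This subsection does not use periodicity. We write $\varrho=\rin$ and make the following hypotheses, with fixed constants $c,C$.

\begin{itemize}
\item[(H1)] $B(a_i,c\eps)\subset\calS_i\subset B(a_i,C\eps)$. There are $\chi_i\in C_c^\infty(\Omega\cap B(a_i,C\eps))$ with $|\chi_i|+\eps|\nabla\chi_i|\le C$, equal to $1$ on $\calS_i$ and to $0$ on the other bodies. Let $\Pi_i$ be the $L^2(B(a_i,c\eps))$ projection onto affine maps. The operator $I\varphi=\sum_i\chi_i\Pi_i\varphi$ satisfies
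\begin{equation}\label{interp}
\|I\varphi\|_{H^1}+\eps^{1/2}\|I\varphi\|_\infty+\eps^{3/2}\|\nabla I\varphi\|_\infty\le C\|\varphi\|_{H^1}.
\end{equation}
\item[(H2)] $c\le\varrho\le C$ in $\F_0$, $\varrho\le C/\eps$ on the bodies, $\|\varrho\|_{3/2}\le C$ and $|\F_0|\ge c$.
\item[(H3)] $X(t,\cdot)$, $0\le t\le T$, are bi-Lipschitz homeomorphisms of $\overline\Omega$. They fix $\partial\Omega$, are isometric on each body, and $X(0)={\rm id}$. With $F=\nabla X$ and $V=\partial_tX$, we have $\det F>0$ and
\[
|F|+|F^{-1}|+|V|+|\nabla V|+|\partial_tV|+|\partial_t\nabla V|\le C .
\]
\item[(H4)] The density $\sigma=\varrho/\det F$ satisfies $|\nabla\sigma|\le C/\eps$ in $\F_0$. Moreover $\big\||z||\nabla\sigma|\big\|_{L^2(\F_0)}\le C\|z\|_{H^1}$ for all $z\in H_0^1(\Omega)$ that vanish on the bodies.
\item[(H5)] For all $t$ and all $\psi\in H^1_0(\Omega)$ that are $X(t)$-rigid on each body,
\[
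\Big|\int_\Omega\varrho\,\partial_tV\cdot\psi+\int_{\F_0}\PT(\varrho,F,\nabla V):\nabla\psi\Big|\le\kappa\|\psi\|_{H^1}.
\]
\end{itemize}

The estimate \eqref{interp} holds in the two situations that we need. Indeed $|\Pi_i\varphi|\lesssim\eps^{-1/2}\|\varphi\|_6$ on $B(a_i,C\eps)$ and $|\nabla\Pi_i\varphi|\lesssim\eps^{-3/2}\|\nabla\varphi\|_2$. This suffices for a single body. For the periodic family we take for $(\chi_i)$ a rescaled periodic partition of unity, so that $I$ reproduces constants. On each ball $B$ of radius $\eps$, Poincar\'e's inequality then gives $\sup_B|\nabla I\varphi|\lesssim\eps^{-3/2}\|\nabla\varphi\|_{L^2(CB)}$. Summing over the balls yields \eqref{interp}.

\begin{Theorem}\label{thm:stab}
Assume \textup{(H1)--(H5)}. There is $\delta>0$, independent of $\eps$, such that the following holds if
\[
\calE:=\kappa^2+\int_\Omega\varrho|\uin-V(0)|^2\le\delta\eps^3 .
\]
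For every weak solution there are uniformly bi-Lipschitz homeomorphisms $\Psi(t,\cdot)$ of $\overline\Omega$ with $\Psi(t,\cdot)=\eta_i(t)$ on $\calS_i$. With $\hat\rho=\rho\circ\Psi$ and $\hat u=u\circ\Psi$, they satisfy
\begin{gather*}
\sup_{t\le T}\Big(\|\Psi-X\|_{H^1}^2+\eps\|\Psi-X\|_\infty^2+\eps^3\|\nabla(\Psi-X)\|_\infty^2\Big)\lesssim\calE,\\
\operatorname*{ess\,sup}_{t\le T}\Big(\int_\Omega\hat\rho|\hat u-V|^2+\int_{\F_0}H(\hat\rho|\sigma)\Big)+\int_0^T\|\hat u-V\|_{H^1}^2\lesssim\calE .
\end{gather*}
\end{Theorem}

\begin{proof}
\emph{Step 1: the change of variables.} Let $d_i(t,\cdot)$ be the affine map that equals $\eta_i(t)-X(t,\cdot)$ on $\calS_i$. Put
\[
D=\sum_i\chi_id_i,\qquad\Psi=X+D,\qquad\Lambda(t)=\|D(t)\|_{H^1}.
\]
Then $\Psi=\eta_i$ on $\calS_i$, $\Lambda$ is continuous and $\Lambda(0)=0$. Since $ID=D$, the estimate \eqref{interp} gives
\begin{equation}\label{Dbound}
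\eps^{1/2}\|D\|_\infty+\eps^{3/2}\|\nabla D\|_\infty\lesssim\Lambda,\qquad\eps^3\sum_i|\nabla d_i|^2\lesssim\Lambda^2 .
\end{equation}
Fix a small $\delta_0$, and let $[0,T_*]\subset[0,T]$ be the largest interval on which $\Lambda\le\delta_0\eps^{3/2}$. On this interval $D\circ X^{-1}$ has Lipschitz constant at most $1/2$. So $\Psi=({\rm id}+D\circ X^{-1})\circ X$ is uniformly bi-Lipschitz, it maps $\F_0$ onto $\F(t)$, and the bodies are separated. We work on $[0,T_*]$ and write $\hat f=f\circ\Psi$. On $\calS_i$ we have $\hat u-V=\partial_td_i$, so
\begin{equation}\label{Dt}
\partial_tD=I(\hat u-V).
\end{equation}

\emph{Step 2: the comparison fields.} For a family of vectors $o=(o_i)$ define
\[
K[o]=\sum_i\chi_i\;o_i\times\big(d_i(a)-d_i(a_i)\big).
\]
The balls $B(a_i,C\eps)$ have bounded overlap, and
\begin{equation}\label{Kpt}
|K[o]|+\eps|\nabla K[o]|\lesssim\eps\sum_i|o_i||\nabla d_i|\mathbf 1_{B(a_i,C\eps)} .
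\end{equation}
On $\calS_i$ we have $V=c_i+\omega_i\times X$, and $|\omega_i|+|\omega_i'|\lesssim1$ by (H3). Put $K=K[\omega]$. Then $V+K$ is $\Psi$-rigid on each body. We define
\[
U=(V+K)\circ\Psi^{-1},\qquad r=\sigma\circ\Psi^{-1},\qquad z=u-\partial_t\Psi\circ\Psi^{-1}.
\]
The field $U$ is Lipschitz in $(t,x)$ and rigid on the true bodies. The function $r$ equals $\rho$ on the bodies. Its restriction to the fluid has a positive Lipschitz extension. So Lemma \ref{lem:rel} applies. The field $z$ vanishes on the bodies.

Let $N=\|\hat e\|_{H^1}$, where $\hat e=\hat u-V-K$. By \eqref{Dt} we have $\partial_tD=I(\hat e+K)$ and $\hat z=\hat e+K-\partial_tD$. Hence \eqref{interp}, \eqref{Dbound} and \eqref{Kpt} give
\begin{equation}\label{aux}
\|K\|_{H^1}+\eps^{3/2}\|\nabla K\|_\infty\lesssim\Lambda,\qquad\|\partial_tD\|_{H^1}+\|\partial_tK\|_{H^1}+\|\hat z\|_{H^1}\lesssim N+\Lambda .
\end{equation}
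In particular $|\nabla U|\lesssim1$.

The energy inequality and (H2) give $\|\rho\|_{3/2}\lesssim1$, so $\|\sqrt\rho\,\varphi\|_2\lesssim\|\varphi\|_{H^1}$ for all $\varphi$. The total mass is bounded below. Thus the mean $\langle e\rangle$ of $e$ satisfies $|\langle e\rangle|\lesssim\int\rho|e|+\int\rho|e-\langle e\rangle|\lesssim E^{1/2}+\|\nabla e\|_2$, and
\begin{equation}\label{poinc}
N^2\lesssim\|\nabla e\|_2^2+E .
\end{equation}

\emph{Step 3: the remainder.} Put $q=E/\eps^3$. Then \eqref{dens} becomes
\begin{equation}\label{dens2}
\int_{\F(t)}|\rho-r||\varphi|\lesssim(1+q^{1/6})E^{1/2}\big(\|\varphi\|_2+\eps^{1/2}\|\varphi\|_3\big).
\end{equation}
Since $\partial_t\sigma=-\sigma\tr(\nabla VF^{-1})$, the chain rule gives
\begin{align*}
(\partial_t+u\cdot\nabla)U&=(\partial_tV+\partial_tK)\circ\Psi^{-1}+z\cdot\nabla U,\\
\partial_tr+u\cdot\nabla r+r\DIV U&=z\cdot\nabla r+r\,\Theta\circ\Psi^{-1}\quad\text{in }\F(t),
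\end{align*}
where $\Theta=\tr\big((\nabla V+\nabla K)(\nabla\Psi)^{-1}-\nabla VF^{-1}\big)$. We split $\calR=\calR_1+\dots+\calR_6$ with
\begin{align*}
\calR_1&=-\int_\Omega\rho e\cdot\big(z\cdot\nabla U+\partial_tK\circ\Psi^{-1}\big),&
\calR_2&=-\int_{\F(t)}(\rho-r)\,e\cdot\partial_tV\circ\Psi^{-1},\\
\calR_3&=-(\gamma-1)\int_{\F(t)}H(\rho|r)\DIV U,&
\calR_4&=-\int_{\F(t)}(\rho-r)\,p'(r)\,\Theta\circ\Psi^{-1},\\
\calR_5&=-\int_{\F(t)}(\rho-r)P''(r)\,z\cdot\nabla r,
\end{align*}
and
\[
\calR_6=-\int_\Omega re\cdot\partial_tV\circ\Psi^{-1}-\int_{\F(t)}\big(\bbS(\nabla U)-p(r)\Id\big):\nabla e .
\]
By \eqref{aux} and \eqref{dens2},
\[
|\calR_1|\lesssim E^{1/2}(N+\Lambda),\qquad|\calR_2|\lesssim(1+q^{1/6})E^{1/2}N,\qquad|\calR_3|\lesssim E .
\]
Next, $|\Theta|\lesssim|\nabla D|+|\nabla K|$. So $\|\Theta\|_2\lesssim\Lambda$ and $\|\Theta\|_\infty\lesssim\eps^{-3/2}\Lambda$, whence $\|\Theta\|_3\lesssim\eps^{-1/2}\Lambda$. This gives $|\calR_4|\lesssim(1+q^{1/6})E^{1/2}\Lambda$.

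The term $\calR_5$ contains the large gradient of $r$. Since $\hat z$ vanishes on the bodies, (H4) shows that $\varphi=|\hat z||\nabla\sigma|$ satisfies $\|\varphi\|_2\lesssim\|\hat z\|_{H^1}$ and $\|\varphi\|_6\lesssim\eps^{-1}\|\hat z\|_{H^1}$. By interpolation $\|\varphi\|_3\lesssim\eps^{-1/2}\|\hat z\|_{H^1}$. Therefore
\[
|\calR_5|\lesssim(1+q^{1/6})E^{1/2}(N+\Lambda).
\]

In $\calR_6$ we change variables by $\Psi$ and obtain
\[
-\calR_6=\int_\Omega\sigma\det\nabla\Psi\;\partial_tV\cdot\hat e+\int_{\F_0}\Big(\bbS\big((\nabla V+\nabla K)(\nabla\Psi)^{-1}\big)-p(\sigma)\Id\Big)\cof\nabla\Psi:\nabla\hat e .
\]
The factor $\sigma\det\nabla\Psi$ equals $\varrho$ on the bodies and $\varrho+O(|\nabla D|)$ in $\F_0$. The stress differs from $\PT(\varrho,F,\nabla V)$ by $O(|\nabla D|+|\nabla K|)$. So, up to an error $O(\Lambda N)$, the quantity $-\calR_6$ is the expression in (H5) evaluated at $\hat e$.

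On $\calS_i$ we have $\hat e=b_i+o_i\times\Psi$ for some vectors $b_i,o_i$, and $\eps^3\sum_i|o_i|^2\lesssim N^2$. The field $\psi=\hat e-K[o]$ is $X$-rigid on each body. By \eqref{Dbound} and \eqref{Kpt},
\[
\|K[o]\|_{H^1}\lesssim\|\nabla D\|_\infty N\lesssim N,\qquad\eps^{-1}\|K[o]\|_1+\|\nabla K[o]\|_1\lesssim\eps^3\sum_i|o_i||\nabla d_i|\lesssim\Lambda N .
\]
We apply (H5) to $\psi$, and use $|\PT|\lesssim1$ and $\varrho\lesssim1/\eps$ for the contribution of $K[o]$. This yields $|\calR_6|\lesssim(\kappa+\Lambda)N$.

\emph{Step 4: conclusion.} Lemma \ref{lem:rel}, \eqref{poinc} and Young's inequality give, for a.e.\ $\tau\le T_*$,
\[
E(\tau)+\int_0^\tau N^2\lesssim y(\tau):=\calE+\int_0^\tau\big((1+q^{1/3})E+\Lambda^2\big).
\]
By \eqref{aux} also $\Lambda(\tau)^2\lesssim\int_0^\tau(N^2+\Lambda^2)\lesssim y(\tau)$. Thus the absolutely continuous function $y$ satisfies
\[
y'\le C\big(1+(y/\eps^3)^{1/3}\big)y,\qquad y(0)=\calE\le\delta\eps^3 .
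\]
If $\delta$ is small, it follows that $y\le e^{2CT}\calE<\eps^3$ and $\Lambda<\delta_0\eps^{3/2}$ on $[0,T_*]$. Hence $T_*=T$. The stated estimates follow from \eqref{Dbound} and \eqref{aux}.
\end{proof}

\subsection{The cell problem}\label{sec:cell}

We shall use the following fact several times.

\begin{Lemma}\label{lem:homeo}
Let $Z:\R^3\to\R^3$ be Lipschitz, and $C^1$ up to both sides of a locally finite family of disjoint smooth closed surfaces. Assume that $\det\nabla Z\ge c>0$ and that $Z$ differs from an invertible linear map by a bounded function. Then $Z$ is a homeomorphism, and its inverse has Lipschitz constant at most $\|(\nabla Z)^{-1}\|_\infty$.
\end{Lemma}

\begin{proof}
On an interface the two values of $\nabla Z$ differ by a matrix of rank at most one. So the determinant is affine, hence positive, on the segment joining them. By Clarke's theorem \cite{Cla}, a Lipschitz map is locally bi-Lipschitz near a point where its generalized Jacobian consists of invertible matrices. Thus $Z$ is a proper local homeomorphism of $\R^3$, and so it is a homeomorphism. The gradient of $Z^{-1}$ is $(\nabla Z)^{-1}\circ Z^{-1}$.
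\end{proof}

The lemma applies to cell deformations. Indeed $\det G=\int_Y\det\nabla Z>0$ in case (P). In case (I), $Z-Gy$ and its gradient tend to zero at infinity.

We write a cell deformation as $Z=G\theta+\xi$ with $\xi\in\calX$, so that $Z=\xi$ on each $\calS^j$. The states $\zeta=(G,\xi)$ for which $F=G\nabla\theta+\nabla\xi$ satisfies $\inf\det F>0$ form an open set $\mathcal O\subset\R^{3\times3}\times\calX$.

Let $\calW$ be the space of $w=(W,(c_j,\omega_j)_j)$, where $W\in\calX$ vanishes on the bodies and $c_j,\omega_j\in\R^3$. In case (P) we require $c_1=0$ and extend $\chi^j$ periodically. Put
\[
L_\xi w=W+\sum_j\chi^j\,(c_j+\omega_j\times\xi).
\]
Up to constants in case (P), the cell test functions are the fields $L_\xi\tilde w$, where now $\tilde W$ is any $H^1$ field that vanishes on the bodies and has compact support in $Y$. Let $\calZ$ be the space of linear forms
\[
\tilde w\mapsto\int_{Y_f}\Theta:\nabla\tilde W+\ell(\tilde c,\tilde\omega),\qquad\Theta\in H^3(Y_f),\quad\ell\text{ linear},
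\]
with the quotient norm. Let $\varrho$ be a positive constant in case (I), and an element of $H^3(Y_f)$ with positive infimum in case (P). Define
\[
\calC(\varrho,\zeta,\dot G,w):\ \tilde w\mapsto\int_{Y_f}\PT\big(\varrho,F,\dot G\nabla\theta+\nabla L_\xi w\big):\nabla L_\xi\tilde w .
\]

\begin{Lemma}\label{lem:cell}
The map $\calC$ is smooth with values in $\calZ$ and affine in $(\dot G,w)$. The operator $\partial_w\calC$ depends only on $\zeta\in\mathcal O$ and is an isomorphism from $\calW$ onto $\calZ$.
\end{Lemma}

\begin{proof}
Smoothness holds because $H^3$ is an algebra embedded in $C^1$. In case (I) one first subtracts the constant $\PT(\varrho,G,\dot G)$, which contributes only to $\ell$.

Let $\psi=L_\xi w$ and $v=\psi\circ Z^{-1}$. The field $v$ is rigid on the deformed bodies. It is $G\Z^3$-periodic in case (P) and lies in $L^6$ in case (I). Integrating over a deformed period or over $\R^3$, we obtain as in \eqref{korn}
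\[
(\partial_w\calC\,w)[w]=\int\bbS(\nabla v):\nabla v\ge\mu\int|\nabla v|^2\ge c\|\nabla\psi\|_{L^2(Y)}^2 .
\]
The right-hand side controls each $\omega_j$, because $F$ is invertible. It then controls each $c_j$, by Sobolev's inequality in case (I) and by Poincar\'e's inequality and $c_1=0$ in case (P). Finally it controls $\|\nabla W\|_2$. So the Lax--Milgram theorem gives a unique weak solution for each datum in $\calZ$.

The component $W$ solves a Dirichlet problem in $Y_f$ for a system in divergence form whose right-hand side is the divergence of an $H^3$ matrix. The coefficients are in $H^3$, up to a constant in case (I). They satisfy the Legendre--Hadamard condition, since
\begin{equation}\label{LH}
\bbS(b\otimes n):(b\otimes n)\ge\mu|b|^2|n|^2 .
\end{equation}
Elliptic regularity gives $\nabla W\in H^3(Y_f)$. In case (I) one sums the local estimates over unit cubes.
\end{proof}

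Thus the equation $\calC=0$ is solved by $w=\mathsf M(\zeta)\dot G+\mathsf n(\varrho,\zeta)$, with smooth maps $\mathsf M$ and $\mathsf n$. For a given smooth $G(t)$, the cell problem becomes the ordinary differential equation
\begin{equation}\label{ode}
\partial_t\xi=L_\xi\big(\mathsf M(\zeta)\partial_tG+\mathsf n(\varrho,\zeta)\big),\qquad\xi(0)=y-\theta,
\end{equation}
in $\calX$. On $\calS^j$ it reads $\partial_t\xi=c_j+\omega_j\times\xi$, so $\xi$ remains an isometry there. The term with $\varrho_*$ in \eqref{cellI} adds to $\calC$ an element of $\calZ$ which is smooth in $(t,\xi)$. The Cauchy--Lipschitz theorem therefore gives the existence and uniqueness claimed in Theorem \ref{thm:one}(iii).

\subsection{Proof of Theorem \ref{thm:one}}

We drop the index $\eps$.

\begin{proof}[Proof of \textup{(i)} and \textup{(ii)}]
Let $s=0$ in case (i) and $s=1$ in case (ii). We work up to the first time at which $h$ is at a fixed small distance from the claimed limit path. Until then the body stays away from $\partial\Omega$, and the estimates below show that this time is not reached.

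Let $\chi_\eps=\chi((x-h)/\eps)$ be a cut-off which equals $1$ near the body and is supported in $B=B(h,C\eps)$. We apply Lemma \ref{lem:rel} with $r=\bar\rho$ and $U=\bar u+W$, where
\[
W=\chi_\eps\big(\bar u(t,h)-\bar u\big)+\frac s2\curl\Big(\chi_\eps\,\big(v_0-\bar u(t,h)\big)\times(x-h)\Big).
\]
On the body $U$ equals $v:=\bar u(t,h)$ in case (i) and $v:=v_0$ in case (ii). The field $W$ is supported in $B$, and
\[
|W|+|\DIV W|\lesssim1,\qquad|\nabla W|\lesssim1+\frac s\eps,\qquad|\partial_tW|\lesssim\Big(1+\frac s\eps\Big)(1+|h'|),\qquad\|W\|_{H^1}^2\lesssim\eps^3+s\eps .
\]
Put $N=\|e\|_{H^1}\lesssim\|\nabla e\|_2$. On the body $e$ is a rigid field, whose value at $h$ is $h'-v$. Since $\|e\|_6\lesssim N$, scaling gives
\begin{equation}\label{hprime}
|h'-v|\lesssim\eps^{-1/2}N .
\end{equation}
The energy inequality gives $E\lesssim1$ and $\|\rho\|_{L^{3/2}(\F(t))}\lesssim1$.

Let $\bar f=\partial_t\bar u+\bar u\cdot\nabla\bar u$. We add to $\calR$ the momentum equation of $(\bar\rho,\bar u)$ tested with $e$, and use the continuity equation of $\bar\rho$. We find
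\begin{align*}
\calR={}&J+\int_{\calS(t)}\bar\rho\,e\cdot\bar f-\int_{\F(t)}\Big((\rho-\bar\rho)e\cdot\bar f+\rho e\cdot\big((e+W)\cdot\nabla\bar u\big)+\bbS(\nabla W):\nabla e\Big)\\
&-\int_{\F(t)}\Big((\gamma-1)H(\rho|\bar\rho)\DIV U+(\rho-\bar\rho)P''(\bar\rho)\big((e+W)\cdot\nabla\bar\rho+\bar\rho\DIV W\big)\Big),\\
J={}&-\int_{\calS(t)}\rho e\cdot v'-\int_{\F(t)}\rho e\cdot(\partial_t+u\cdot\nabla)W .
\end{align*}
By \eqref{dens}, $|\calR-J|\lesssim A+A^{1/2}N$ with $A=E+\eps^3+s\eps$.

In case (i) let $M_B=\int_B\rho\lesssim m+\eps^3+\eps E^{2/3}$. Then $M_B\lesssim\eps$ and $M_B\lesssim m+\eps^3+E$. By \eqref{hprime},
\[
|J|\lesssim\int_B\rho|e|\big(1+|e|+|h'|\big)\lesssim E+E^{1/2}M_B^{1/2}(1+\eps^{-1/2}N)\lesssim E+m+\eps^3+E^{1/2}N .
\]
Since $E(0)\lesssim\iota+m+\eps^3$, Gronwall's lemma gives $\int N^2\lesssim\iota+m+\eps^3$. By \eqref{hprime} we obtain $\|h'-\bar u(t,h)\|_{L^2}^2\lesssim\eps^2+(m+\iota)/\eps$. As $|h(0)|\lesssim\eps$ and $\bar u$ is Lipschitz, (i) follows.

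In case (ii) we have $v'=0$ and $E(0)\lesssim\eps$. Put
\[
\beta=\eps^{-1}\|\rho\|_{L^{3/2}(B\cap\F(t))}\lesssim\eps+\eps^{1-3/\gamma}E^{1/\gamma}.
\]
H\"older's inequality and \eqref{hprime} give $|J|\lesssim\beta(\eps^{1/2}N+N^2)$. Hence, for a.e.\ $\tau$,
\[
E(\tau)+\int_0^\tau N^2\le C_1y(\tau),\qquad y(\tau):=\eps+\int_0^\tau\big(E+\beta(\eps+N^2)\big).
\]
As long as $y\le5e^{2C_1T}\eps$, we have $\beta\lesssim\eps+\eps^{1-2/\gamma}$, which tends to zero because $\gamma>2$. For small $\eps$ it follows that $y\le4\eps+2C_1\int y$, so $y\le4e^{2C_1T}\eps$. By continuity this bound holds throughout. Since $m|h'-v_0|^2\le2E$, (ii) follows.
\end{proof}

\begin{proof}[Proof of \textup{(iii)}]
Write $Z=G\theta+\xi$. Let $R=\eps^{-1/5}$ and $\xi_R=\chi(y/R)\xi$, where $\chi\in C_c^\infty(B(0,2))$ equals $1$ on $B(0,1)$. Since $\xi$ takes values in $L^6$, we have $\xi_R\to\xi$ in $C^2([0,T_1];\calX)$. We apply Theorem \ref{thm:stab} to
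\[
X(t,a)=\bar X\big(t,\eps\theta(a/\eps)\big)+\eps\,\xi_R(t,a/\eps).
\]
This map equals $\bar X(t,0)+\eps Z(t,a/\eps)$ on the body and $\bar X$ for $|a|\ge2\eps R$, and $X(0)={\rm id}$. For $|a|\le2\eps R$ its gradient is uniformly close to $\nabla Z(t,a/\eps)$. Lemma \ref{lem:homeo}, applied to $\bar X^{-1}\circ X$ extended by the identity, gives (H3). Hypotheses (H1) and (H2) are clear.

In the fluid, $|\nabla\sigma|\lesssim1+\eps^{-1}(|\nabla^2\theta|+|\nabla^2\xi_R|)(a/\eps)$. So $|\nabla\sigma|\lesssim1/\eps$ and $\|\nabla\sigma\|_3\lesssim1$. Then (H4) follows from $H^1\subset L^6$.

For (H5), let $\bar\PT=\PT(\rho_0,\nabla\bar X,\partial_t\nabla\bar X)$ and
\begin{align*}
\Theta^\eps(y)&=\big(\mathbf 1_{\F_0}\PT(\rho_0,F,\nabla V)-\bar\PT\big)(\eps y),\\
\Theta(y)&=\mathbf 1_{Y_f}\PT\big(\rho_0(0),\nabla Z,\partial_t\nabla Z\big)-\PT\big(\rho_0(0),G,\partial_tG\big).
\end{align*}
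Define $\Theta_R$ like $\Theta$, with $\xi_R$ in place of $\xi$. Both $\Theta^\eps$ and $\Theta_R$ vanish for $|y|\ge2R$, and they differ by $O(\eps R)$. Hence, uniformly in time,
\[
\|\Theta^\eps-\Theta\|_{L^2(\R^3)}\lesssim\eps R^{5/2}+\|\xi_R-\xi\|_{C^1([0,T_1];\calX)}\longrightarrow0 .
\]
Let $\psi\in H^1_0(\Omega)$ be $X$-rigid on the body. Then $\psi(\eps\,\cdot)$ is a cell test function. From the expression in (H5) we subtract the equation $\rho_0\partial_t^2\bar X=\DIV\bar\PT$ tested with $\psi$, and $\eps^2$ times \eqref{cellI} tested with $\psi(\eps\,\cdot)$. What remains is
\[
\int_\Omega f\cdot\psi+\int_\Omega(\Theta^\eps-\Theta)(a/\eps):\nabla\psi .
\]
On the body, $f=\rin\partial_tV-\eps^{-1}\varrho_*(a/\eps)\partial_t^2\bar X(t,0)-\rho_0\partial_t^2\bar X=o(1/\eps)$. In the fluid, $f=\rho_0(\partial_tV-\partial_t^2\bar X)$ is $O(\eps)$ and is supported in $|a|\le2\eps R$. So $\|f\|_{6/5}=o(\eps^{3/2})$, and (H5) holds with $\kappa=o(\eps^{3/2})$.

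Finally $\int\rin|V(0)-u_0|^2\lesssim\eps^2(m+\eps^3R^3)=o(\eps^3)$. Thus $\calE=o(\eps^3)$, and Theorem \ref{thm:stab} gives $\sup_t\|\Psi-X\|_\infty=o(\eps)$. On the body this is the claim.
\end{proof}

\subsection{Solution of the effective system}

From now on we are in case (P). By Section \ref{sec:cell}, the system \eqref{eff} is equivalent to the following system for $\bar V=\partial_t\bar X$ and $\zeta=(G,\xi)$:
\begin{equation}\label{red}
m\,\partial_t\bar V=\DIV\big(\bbA(\zeta)\nabla\bar V+\Pi(\rho_0,\zeta)\big),\qquad\partial_t\zeta=\Big(\nabla\bar V,\ L_\xi\big(\mathsf M(\zeta)\nabla\bar V+\mathsf n(\rho_0,\zeta)\big)\Big).
\end{equation}
The maps $\bbA$ and $\Pi$ are smooth.

The first equation is parabolic. To see this, let $v=(\dot G\theta+L_\xi\mathsf M\dot G)\circ Z^{-1}$. This field is rigid on the deformed bodies, and it is the sum of $z\mapsto\dot GG^{-1}z$ and a periodic field. The cell equation tested with $L_\xi\mathsf M\dot G$ and Jensen's inequality give
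\[
\bbA(\zeta)\dot G:\dot G=\int_{\R^3/G\Z^3}\bbS(\nabla v):\nabla v\ge(\det G)\;\bbS(\dot GG^{-1}):\dot GG^{-1}.
\]
By \eqref{LH}, $\bbA(\zeta)$ satisfies the Legendre--Hadamard condition.

In the next lemma $H^s=H^s(\Tor)$, with values in the appropriate space, and $\mathbb E_s$ is the space of pairs
\[
V\in L^2(0,T;H^{s+1})\cap H^1(0,T;H^{s-1}),\qquad\zeta\in H^1\big(0,T;H^s(\Tor;\R^{3\times3}\times\calX)\big).
\]

\begin{Lemma}\label{lem:lin}
Let $s\ge3$ be an integer. Let $\bbA,\mathsf C\in C([0,T];H^s)$ and $\mathsf B,\mathsf D\in L^2(0,T;H^s)$ take values in bounded linear operators, and let $\bbA$ satisfy the Legendre--Hadamard condition uniformly. Then, for all $f\in L^2H^{s-1}$, $k\in L^2H^s$ and initial data in $H^s$, the system
\[
m\,\partial_tV=\DIV(\bbA\nabla V+\mathsf B\zeta)+f,\qquad\partial_t\zeta=\mathsf C\nabla V+\mathsf D\zeta+k
\]
has a unique solution in $\mathbb E_s$, which depends continuously on the data.
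\end{Lemma}

\begin{proof}
Divide the first equation by $m$ and apply $\partial^\alpha$, $|\alpha|\le s$, to both equations. We use G\aa rding's inequality, the algebra property of $H^s$ and the bound $\|[\partial^\alpha,\bbA]\nabla V\|_2\le C\|\bbA\|_{H^s}\|V\|_{H^s}$. With $\mathcal Y=\|V\|_{H^s}^2+\|\zeta\|_{H^s}^2$, this gives
\[
\mathcal Y'+c\|V\|_{H^{s+1}}^2\le C\big(1+\|\mathsf B\|_{H^s}^2+\|\mathsf D\|_{H^s}^2\big)\mathcal Y+C\|f\|_{H^{s-1}}^2+\|k\|_{H^s}^2 .
\]
Gronwall's lemma and the equations bound the $\mathbb E_s$ norm. The bound is uniform along the linear homotopy to the system $\partial_tV=\Delta V+f$, $\partial_t\zeta=k$. Existence follows by the method of continuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:susp}\textup{(a)}]
Consider the map $\Phi$ which sends $(\bar V,\zeta)\in\mathbb E_3$, with $\zeta$ valued in $\mathcal O$, to its initial values and to its residuals in \eqref{red}. It is smooth with values in the space of data of Lemma \ref{lem:lin}. By that lemma its derivative is invertible at every point.

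Let $f$ be the residual on $[0,1]$ of the time independent pair $\bar V=u_0$, $\zeta=(\Id,y-\theta)$. As $\tau\to0$, the function $f\mathbf 1_{\{t>\tau\}}$ tends to $f$ in $L^2H^2\times L^2H^3$. By the inverse function theorem, for small $\tau$ it is the residual of a pair with the same initial values. That pair solves \eqref{red} on $[0,\tau]$. Uniqueness follows from Lemma \ref{lem:lin}, applied to the difference of two solutions on successive short intervals.

For smoothness we use the parameter trick of Angenent \cite{Ang}. The translate of the solution by $h\in\R^3$ solves the problem with translated $\rho_0$ and $u_0$, and these depend smoothly on $h$. By the implicit function theorem the translate depends smoothly on $h$ in $\mathbb E_3$. So the solution lies in every $\mathbb E_s$. Its time derivatives are then obtained from \eqref{red}.
\end{proof}

\subsection{Passage to the limit for suspensions}

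\begin{proof}[Proof of Theorem \ref{thm:susp}\textup{(b)}]
\emph{Step 1: an exactly rigid ansatz.} We look for an approximate flow of the form
\begin{equation}\label{ansatz}
X(t,a)=\tilde X(t,A)+\eps\,\xi(t,A,y),\qquad y=a/\eps,\quad A=\eps\theta(a/\eps).
\end{equation}
As in periodic unfolding \cite{CDG}, the slow variable $A$ is constant on each body. So $X$ is an isometry on the bodies as soon as $\xi(t,A,\cdot)$ is one. We regard $A$ and $y$ as independent variables, and write $\tilde V=\partial_t\tilde X$ and $\partial_t\xi=L_\xi w$. Then
\begin{gather*}
\varrho=\rho_0\big(A+\eps(y-\theta(y)),y\big),\qquad V=\tilde V+\eps L_\xi w,\\
F=(\nabla\tilde X+\eps\nabla_A\xi)\nabla\theta+\nabla_y\xi,\qquad\dot F=(\nabla\tilde V+\eps\nabla_AL_\xi w)\nabla\theta+\nabla_yL_\xi w .
\end{gather*}
Put $\PT=\PT(\varrho,F,\dot F)$ in $Y_f$. The matrix $\PT\nabla\theta^T$ vanishes near the bodies, and we extend it by zero. We have $\DIV_a\PT=\eps^{-1}\DIV_y\PT+\DIV_A(\PT\nabla\theta^T)$. We therefore consider the system
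\begin{gather}
\partial_t\tilde X=\tilde V,\qquad\partial_t\xi=L_\xi w,\label{e1}\\
\int_Y\big(\varrho\,\partial_tV-\DIV_A(\PT\nabla\theta^T)\big)\,dy=0,\label{e2}\\
\int_{Y_f}\PT:\nabla_yL_\xi\tilde w\,dy+\eps\int_Y\big(\varrho\,\partial_tV-\DIV_A(\PT\nabla\theta^T)\big)\cdot L_\xi\tilde w\,dy=0\quad\text{for all }\tilde w .\label{e3}
\end{gather}
The last line is an equation in $\calZ$, since every field in $H^2(Y_f)$ is the divergence of a matrix in $H^3(Y_f)$. The system depends smoothly on $\eps$, and for $\eps=0$ it is \eqref{eff}.

\emph{Step 2: correctors.} We substitute $\Xi=(\tilde X,\xi,\tilde V,w)=\Xi^0+\eps\Xi^1+\eps^2\Xi^2$, where $\Xi^0$ is the given smooth solution of \eqref{eff}, and expand in $\eps$. For $l=1,2$, the coefficient of $\eps^l$ is the linearization of \eqref{eff} at $\Xi^0$, applied to $\Xi^l$, plus smooth terms that depend only on $\Xi^0,\dots,\Xi^{l-1}$.

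By Lemma \ref{lem:cell}, the equation coming from \eqref{e3} determines $w^l$ as an affine function of $\nabla\tilde V^l$ and $\zeta^l=(\nabla\tilde X^l,\xi^l)$. The other equations then form the linearization of \eqref{red}, with smooth sources. Lemma \ref{lem:lin}, used for every $s$, gives a smooth solution on all of $[0,T]$ with $\tilde X^l(0)=0$, $\xi^l(0)=0$ and $\tilde V^l(0)=0$.

By Taylor's formula, $\Xi$ satisfies \eqref{e1}--\eqref{e3} up to errors $O(\eps^3)$, together with all their derivatives in $(t,A)$. The first equation of \eqref{e1} holds exactly. We keep $\tilde X$, $\tilde V$ and $w$, and replace $\xi$ by the exact solution of the linear equation $\partial_t\xi=L_\xi w$ with $\xi(0)=y-\theta$. This changes $\xi$ by $O(\eps^3)$ in $C^\infty([0,T]\times\Tor;\calX)$. Now \eqref{e1} is exact, and the errors in \eqref{e2} and \eqref{e3} are still $O(\eps^3)$.

\emph{Step 3: the hypotheses of Theorem \ref{thm:stab}.} The map \eqref{ansatz} is an isometry on each body, and $X(0)={\rm id}$. It satisfies
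\begin{equation}\label{close}
|X-\bar X|+|V-\partial_t\bar X|+|F-\nabla_yZ(t,a,a/\eps)|+|\nabla V-\partial_t\nabla_yZ(t,a,a/\eps)|\lesssim\eps .
\end{equation}
Lemma \ref{lem:homeo} gives (H3), and (H1) and (H2) are clear. We have $|\nabla\sigma|\lesssim1/\eps$ in the fluid because $H^3(Y_f)\subset C^1$. A field $z$ that vanishes on all the bodies satisfies $\|z\|_2\lesssim\eps\|\nabla z\|_2$, so (H4) holds.

For (H5), let $n$ be the outer normal of $\calS^j$ and set
\begin{gather*}
\mathfrak r=-\DIV_y\PT+\eps\big(\varrho\,\partial_tV-\DIV_A(\PT\nabla\theta^T)\big)\quad\text{in }Y_f,\\
\mathfrak f_j=\eps\int_{\calS^j}\varrho\,\partial_tV-\int_{\partial\calS^j}\PT n,\qquad\mathfrak t_j=\eps\int_{\calS^j}\xi\times\varrho\,\partial_tV-\int_{\partial\calS^j}\xi\times\PT n .
\end{gather*}
The left-hand side of \eqref{e3} equals $\int_{Y_f}\mathfrak r\cdot L_\xi\tilde w+\sum_j(\mathfrak f_j\cdot\tilde c_j+\mathfrak t_j\cdot\tilde\omega_j)$. Hence $\mathfrak r=O(\eps^3)$ in $H^2(Y_f)\subset L^\infty$, and also $\mathfrak t_j=O(\eps^3)$ for all $j$ and $\mathfrak f_j=O(\eps^3)$ for $j\ge2$. The sum $\int_{Y_f}\mathfrak r+\sum_j\mathfrak f_j$ is $\eps$ times the left-hand side of \eqref{e2}. So $\mathfrak f_1=O(\eps^3)$ as well.

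Let $\psi\in H^1(\Tor)$ be $X$-rigid on each body, and write $\psi=c_{k,j}+o_{k,j}\times\eps\xi$ on $\eps(k+\calS^j)$. After an integration by parts, the expression in (H5) equals
\[
\eps^{-1}\int_{\F_0}\mathfrak r\cdot\psi+\sum_{k,j}\Big(\eps^2\,\mathfrak f_j(t,\eps k)\cdot c_{k,j}+\eps^3\,\mathfrak t_j(t,\eps k)\cdot o_{k,j}\Big).
\]
Since $\eps^3\sum(|c_{k,j}|+\eps|o_{k,j}|)\lesssim\|\psi\|_1$, this is $O(\eps^2\|\psi\|_1)$. So (H5) holds with $\kappa\lesssim\eps^2$.

At $t=0$ we have $\partial_t\xi^0=v_1+\nabla u_0\,(y-\theta)$ and $A=a-\eps(y-\theta)$. Hence $V(0,a)=u_0(a)+\eps v_1(a,a/\eps)+O(\eps^2)$, and $\calE\lesssim\eps^4+\iota_\eps$. Theorem \ref{thm:stab} applies if $\delta$ is small.

\emph{Step 4: conclusion.} The bodies are the images of the initial ones under the uniformly bi-Lipschitz map $\Psi$, so they stay at distance at least $\eps/C$. Since $\calE\lesssim\eps^3$, we have $|\Psi-\bar X|\lesssim\eps$. The estimates \eqref{each} and \eqref{twoscale} follow from Theorem \ref{thm:stab} and \eqref{close}, where for the density we use $\|\hat\rho-\sigma\|_{3/2}\lesssim\calE^{1/2}+\calE^{2/3}$. Next, $V=\bar u\circ\Psi+O(\eps)$ by \eqref{close}, which gives the two velocity bounds in \eqref{rate}. Finally, let $\|\varphi\|_{W^{1,\infty}}\le1$. Then
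\[
\int\rho_\eps\varphi=\int\hat\rho\,\det\nabla\Psi\;\varphi\circ\Psi=\int\rho_0(a,a/\eps)\,\varphi\circ\bar X\,da+O(\eps)=\int m\,\varphi\circ\bar X+O(\eps)=\int\bar\rho\varphi+O(\eps).\qedhere
\]
\end{proof}

\subsection{Memory of the effective stress}

\begin{proof}[Proof of Proposition \ref{prop:mem}]
Let $\rho_f$ be the initial fluid density. For $\delta=0$ the solution of \eqref{ode} is constant in time. So for small $\delta$ the solution exists on any given interval, and it is smooth in $\delta$.

Write $\PT=\PT'-p(\rho_f)\cof F$. We have $\DIV\cof F=0$ in $Y$, $\int_Y\cof F=\cof G$, and $\cof F:\nabla\psi=0$ on the bodies for every cell test function. Hence the second term drops out of the cell equation and contributes the constant $-p(\rho_f)\Id$ to $\Sigma_c$.

The stress $\PT'$ vanishes for $\delta=0$. Its derivative in $\delta$ is $\bbS(\nabla v)-q\Id$, where $v=\partial_t\partial_\delta Z$ and $q$ is the variation of the pressure. Let $\mathcal V$ be the space of periodic $H^1$ fields which are rigid on the bodies. The field $v$ is rigid on the bodies, $v-g'Ly$ is periodic, and with $k_0=\gamma\rho_f^\gamma$,
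\[
\int_{Y_f}\big(\bbS(\nabla v)-q\Id\big):\nabla\psi=0\quad(\psi\in\mathcal V),\qquad\partial_tq=-k_0\DIV v,\qquad q(0)=0 .
\]
Define $v_L\in L\theta+\mathcal V$ and $\mathcal Gq\in\mathcal V$, up to constants, by
\[
\int_Y\bbS(\nabla v_L):\nabla\psi=0,\qquad\int_Y\bbS(\nabla\mathcal Gq):\nabla\psi=\int_{Y_f}q\DIV\psi\qquad(\psi\in\mathcal V).
\]
Put $d=\DIV v_L$ and $\mathcal B=\DIV\mathcal G$. The operator $\mathcal B$ is bounded, self-adjoint and nonnegative on $L^2(Y_f)$. Its kernel is the orthogonal complement of $\DIV\mathcal V$. We have $v=g'v_L+\mathcal Gq$, so $\partial_tq+k_0\mathcal Bq=-k_0g'd$.

The derivative of $\Sigma_c^\delta:L$ is $\int_{Y_f}(\bbS(\nabla v)-q\Id):\nabla(L\theta)$, and we may replace $L\theta$ by $v_L$ in this integral. This gives the stated formula with
\[
\nu=\int_Y\bbS(\nabla v_L):\nabla v_L\ge2\mu|L|^2,\qquad\mathcal K(t)=k_0\big\langle e^{-k_0t\mathcal B}d,d\big\rangle_{L^2(Y_f)}.
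\]
By the spectral theorem it remains to prove that $d\perp\ker\mathcal B$ and that $d\ne0$.

Let $v'=v_L-Ly$, which is periodic. For a smooth $f$ on $\R^3$, write $[f]=\sum_{j,k}(\chi^jf)(\cdot-k)$, with the original compactly supported $\chi^j$. Since $\tr L=0$, we have $Ly=\frac13\curl(Ly\times y)$. So $v'+\frac13\curl[Ly\times y]$ belongs to $\mathcal V$ and has divergence $d$. Hence $d\perp\ker\mathcal B$.

Suppose that $d=0$. Since $L$ is symmetric, $Ly=\frac12\nabla(y\cdot Ly)$. So $\psi=v'+\frac12\nabla[y\cdot Ly]$ belongs to $\mathcal V$, and $\curl\psi=\curl v'$. Therefore
\[
0=\int_Y\bbS(\nabla v_L):\nabla\psi=\int_Y\mu\curl v'\cdot\curl\psi+(2\mu+\lambda)\,d\DIV\psi=\mu\int_Y|\curl v'|^2 .
\]
The periodic field $v'$ has zero divergence and zero curl, so it is constant. Then $Ly$ is rigid on $\calS^1$, which is impossible for a nonzero symmetric $L$.
\end{proof}

\end{document}
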